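\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbf{R}}
\newcommand{\ep}{\varepsilon}

\title[Semilinear wave equation in cones]{The critical exponent for the
semilinear wave equation in cones, and blow-up in every domain
containing a cone}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study the Dirichlet problem for $u_{tt}-\Delta u=|u|^p$ in domains of
$\R^n$ whose boundary may be unbounded and has no regularity.
If the domain contains an open cone, then nonnegative data of any
amplitude lead to blow-up for all $p$ up to and including the Strauss
exponent, in every dimension $n\ge2$.
If the domain is a cone and $2\le n\le5$, then small data give global
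solutions above this exponent. Thus the Strauss conjecture holds in
every cone of these dimensions. In contrast with the heat equation,
the critical exponent does not depend on the opening of the cone.
We also determine the order of the lifespan at and near the critical power.
\end{abstract}

\maketitle

\section{Introduction}
This paper deals with the initial-boundary value problem
\begin{equation}\label{eq}
\left\{\begin{array}{ll}
 u_{tt}-\Delta u=|u|^p,&(t,x)\in(0,T)\times\Omega,\\
 u=0,&(t,x)\in(0,T)\times\partial\Omega,\\
 (u,u_t)(0,x)=\ep(u_0,u_1)(x),&x\in\Omega.
\end{array}\right.
\end{equation}
Here $\Omega\subset\R^n$ is a connected open set, $n\ge2$, $p>1$ and
$\ep>0$. All functions are real-valued. The data
$(u_0,u_1)\in H_0^1(\Omega)\times L^2(\Omega)$ vanish for $|x|>R$, where
$R\ge1$. Our only hypothesis on $\Omega$ is that it contains an open cone.
After a rigid motion, this means that
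\begin{equation}\label{cone}
 \Gamma_{3\alpha}\subset\Omega\quad\text{for some }\alpha\in(0,\pi/6),
 \qquad\text{where }\ \Gamma_\alpha:=\{x\mid x_1>|x|\cos\alpha\}.
\end{equation}
Half-spaces, wedges, Lipschitz epigraphs, exteriors of cylinders and
exterior domains all have this property.
We ask for the {\em critical exponent}, which separates blow-up from
global existence for small $\ep$.

For $\Omega=\R^n$, Strauss \cite{St} conjectured that it is the positive
root $p_S(n)$ of
$$
 \gamma(n,p):=2+(n+1)p-(n-1)p^2.
$$
John \cite{J} and Glassey \cite{G1,G2} treated $n=3$ and $n=2$.
In higher dimensions, blow-up for $p<p_S(n)$ is due to Sideris \cite{Si},
and global existence above $p_S(n)$ to Zhou \cite{Z1}, Lindblad and Sogge
\cite{LS} and Georgiev, Lindblad and Sogge \cite{GLS}.
Blow-up at $p=p_S(n)$ was shown in \cite{Sc,YZ,Z2}.

The same exponent appears outside a bounded obstacle. Global existence
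for nontrapping obstacles was obtained in \cite{HMSSZ} for $n=3,4$ and in
\cite{SSW} for $n=2$. For blow-up we refer to Zhou and Han \cite{ZH} in the
subcritical case, to Sobajima and Wakasa \cite{SW} for the exterior of a
ball, and to Lai, Liu, Wakasa and Wang \cite{LLWW} for the plane.
Decaying lower order terms are studied in the recent papers
\cite{AMW,ITW}. In all these problems the equation approaches the free
one at infinity.

Much less is known when the boundary reaches infinity. The basic case is
a cone
\begin{equation}\label{exact}
 \Omega=\{r\omega\mid r>0,\ \omega\in\Sigma\},
\end{equation}
where $\Sigma$ is a nonempty connected open proper subset of $S^{n-1}$.
Let $\mu\ge0$ be such that $\mu(\mu+n-2)$ is the first Dirichlet eigenvalue
of $\Sigma$. For smooth $\Sigma$, Levine and Meier \cite{LM} showed that the
critical exponent of the heat equation is $1+2/(n+\mu)$. Ikeda and Sobajima
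\cite{IS} proved corresponding blow-up results for damped waves.
For the undamped equation, the results of Laptev \cite{La} on differential
inequalities give blow-up when
$$
 1<p\le1+\frac{2}{n-1+\mu}.
$$
This bound is less than $p_S(n)$ and tends to $1$ as the cone narrows.
On the existence side, there are Strichartz estimates for plane sectors
\cite{BFM} and for cones over closed manifolds \cite{ZZ}, and there is the
work of Dai, Fang and Wang \cite{DFW} on the related equation with an
inverse-square potential. As far as we know, the critical exponent of
\eqref{eq} has not been determined even for a half-space.
We shall see that the opening of the cone plays no role.

To prove blow-up, we multiply the equation by positive solutions of the
adjoint linear problem and by a cut-off function, as in \cite{YZ,Wa,ISW}.
In a general domain such solutions are not explicit, and nothing can be
said about their size from below outside the cone.
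We therefore construct solutions which concentrate inside the cone, on
all scales simultaneously.

\begin{lemma}\label{lem1}
Assume \eqref{cone}. For each $\lambda>0$ there is
$\phi_\lambda\in C^\infty(\Omega)$ such that
$\Delta\phi_\lambda=\lambda^2\phi_\lambda$,
$\chi\phi_\lambda\in H_0^1(\Omega)$ for all $\chi\in C_0^\infty(\R^n)$, and
\begin{alignat}{2}
\label{ph1}
 0<\phi_\lambda(x)&\le C(1+\lambda|x|)^{-\frac{n-1}2}e^{\lambda|x|}
 &\qquad&(x\in\Omega),\\
\label{ph2}
 \phi_\lambda(x)&\le Ce^{\lambda|x|\cos\alpha}
 &&(x\in\Omega\setminus\Gamma_{2\alpha}),\\
\label{ph3}
 \phi_\lambda(x)&\ge C^{-1}
 &&(x\in\Gamma_{2\alpha},\ 1/4\le\lambda|x|\le4).
\end{alignat}
The constant $C$ depends only on $n$ and $\alpha$.
\end{lemma}

We use the following notion of solution. Let $T\in(0,\infty]$.
A function $u\in L^\infty_{\rm loc}([0,T);H_0^1(\Omega))$ with
$|u|^p\in L^1_{\rm loc}([0,T);L^1(\Omega))$ is a {\em solution on} $[0,T)$
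if it vanishes for $|x|>t+R$ and
\begin{align}\label{sol}
 &\int_0^T\!\!\int_\Omega(u\phi\,\psi''+\nabla u\cdot\nabla\phi\,\psi)\,dxdt\\
 &\qquad=\ep\int_\Omega(u_1\psi(0)-u_0\psi'(0))\phi\,dx
 +\int_0^T\!\!\int_\Omega|u|^p\phi\,\psi\,dxdt\notag
\end{align}
for all $\phi=\phi(x)\in H_0^1(\Omega)\cap L^\infty(\Omega)$ and
$\psi=\psi(t)\in C_0^2([0,T))$. The {\em lifespan} $T_\ep$ is the supremum
of those $T$ for which a solution exists. An upper bound for $T_\ep$ thus
applies to every solution, and we do not need uniqueness.
Our first result concerns data with
\begin{equation}\label{data}
 u_0\ge0,\qquad u_1\ge0,\qquad(u_0,u_1)\ne(0,0).
\end{equation}

\begin{theorem}\label{th1}
Let $n\ge2$ and $1<p\le p_S(n)$, and assume \eqref{cone} and \eqref{data}.
Then $T_\ep<\infty$ for every $\ep>0$.
\end{theorem}

\begin{remark}
It is not enough that $\Omega$ be unbounded. In a slab, the Poincar\'e
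inequality and the conservation of energy make small solutions global for
all $p>1$ with $(n-2)p\le n$.
\end{remark}

We turn to existence, and now let $\Omega$ be a cone \eqref{exact}.
Let $\Delta_\Sigma$ be the Dirichlet Laplacian on $\Sigma$, with form domain
$H_0^1(\Sigma)$. For $s\ge0$ we set
$$
 \Lambda=\Big(-\Delta_\Sigma+\frac{(n-2)^2}4\Big)^{1/2},\qquad
 \mathcal H^s=D(\Lambda^s),\qquad\|f\|_s=\|\Lambda^sf\|_{L^2(\Sigma)}.
$$
The spectrum of $\Lambda$ is discrete and lies in $[1/2,\infty)$.
For $n=2$ this holds because $\Sigma$ is an arc of length at most $2\pi$.
The function $v=r^{(n-1)/2}u$ satisfies
\begin{equation}\label{eqv}
 v_{tt}-v_{rr}+\frac{\Lambda^2-1/4}{r^2}\,v=r^{-\kappa}|v|^p,
 \qquad\kappa:=\frac{(n-1)(p-1)}2.
\end{equation}
We view $v$ as a function of $(t,r)$ with values in $\mathcal H^s$, and
measure it in weighted supremum norms of the kind introduced by John
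\cite{J}. Angular Sobolev norms were used for the Strauss conjecture in
\cite{LS,HMSSZ}.

Given $G(t,r)$, let $\mathcal LG=r^{(n-1)/2}u$, where $u$ is the finite
energy solution of $u_{tt}-\Delta u=r^{-(n-1)/2}G$ with zero initial and
boundary values. We write $\bar t=t+2R$ and
$$
 w_a(t,r)=\frac r{\bar t}\,(\bar t-r)^{-a},\qquad
 E_b(t)=\int_{1/2}^{\bar t}\sigma^{-b}\,d\sigma.
$$
The following estimate gains up to half an angular derivative.

\begin{lemma}\label{lem2}
Let $s\ge0$, $0<\theta\le1/2$, $\theta/2<a<1$ and $b>0$. Suppose that
$G:(0,T)\times(0,\infty)\to\mathcal H^s$ is measurable, vanishes for
$r>t+R$, and satisfies
$$
 \|G(t,r)\|_s\le\bar t^{\,-1-a}(\bar t-r)^{-b}\qquad(r\le t+R).
$$
Then $\mathcal LG$ vanishes for $r>t+R$, and
$$
 \|\mathcal LG(t,r)\|_{s+\theta}\le CE_b(t)\,w_a(t,r)\qquad(r\le t+R)
$$
almost everywhere, with $C$ independent of $T$ and $G$.
\end{lemma}

Since $\partial\Sigma$ is arbitrary, elliptic regularity is not available
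for estimating $|v|^p$ in $\mathcal H^s$. We replace it by the inequality
of Stroock \cite{Str} and Varopoulos \cite{V}. This leads to our second
result.

\begin{theorem}\label{th2}
Let $2\le n\le5$ and let $\Omega$ be a cone \eqref{exact}.
Assume that $p>p_S(n)$, $(n-3)(p-1)\le2$ and $u_0,u_1\in C_0^\infty(\Omega)$.
Then, for all sufficiently small $\ep$, problem \eqref{eq} has a solution
$$
 u\in C([0,\infty);H_0^1(\Omega))\cap C^1([0,\infty);L^2(\Omega)).
$$
\end{theorem}

By Theorems \ref{th1} and \ref{th2}, the critical exponent of every cone of
dimension $2\le n\le5$ is $p_S(n)$. In Section 6 we add lifespan estimates.
In particular, for these cones and smooth data satisfying \eqref{data},
$\log T_\ep$ is comparable to $\ep^{-p(p-1)}$ when $p=p_S(n)$.

\begin{remark}
(i) The condition $(n-3)(p-1)\le2$ is void for $n=2,3$. It reads $p\le3$
for $n=4$ and $p\le2$ for $n=5$, so it always admits the conformal power
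$(n+3)/(n-1)$.
(ii) We do not prove global existence for $n\ge6$. There, half a derivative
is too little for our estimate of the nonlinearity.
\end{remark}

We close this section with some notation. We set $p'=p/(p-1)$, and $B_k$
is the open ball of radius $k$ about the origin. Positive constants $C$ and
$c$ may vary between occurrences, but never depend on $\ep$, $T$ or the
parameters $\lambda,\tau$. We abbreviate $f\le Cg$ by $f\lesssim g$.
In Section 3, $\iint$ is taken with respect to $dxdt$, over
$(0,T)\times\Omega$ unless a region is shown.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemma \ref{lem1}}
We trap $\phi_\lambda$ between two barriers which do not depend on $\Omega$.
Let $S_\alpha=\Gamma_\alpha\cap S^{n-1}$ and
$$
 U(x)=\int_{S_\alpha}e^{x\cdot\omega}d\omega,\qquad
 W(x)=\int_{S^{n-1}\setminus S_\alpha}e^{x\cdot\omega}d\omega,\qquad
 Z=\max\{U-W,0\}.
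$$
Then $\Delta U=U$ and $\Delta W=W$. The standard bound for the integral over
the whole sphere gives
\begin{equation}\label{U1}
 U(x)\lesssim(1+|x|)^{-\frac{n-1}2}e^{|x|}.
\end{equation}
If $x\ne0$ is not in $\Gamma_{2\alpha}$, then the open cap of radius
$\alpha$ about $x/|x|$ is disjoint from $S_\alpha$. Hence
\begin{equation}\label{U2}
 U(x)\le|S_\alpha|\,e^{|x|\cos\alpha}\le W(x)\qquad(x\notin\Gamma_{2\alpha}).
\end{equation}
Since also $U(0)<W(0)$, the support of $Z$ lies in
$\overline{\Gamma_{2\alpha}}\setminus\{0\}\subset\Gamma_{3\alpha}$.
On the positive $x_1$-axis we have $U\ge ce^{|x|\cos(\alpha/2)}$ and
$W\le Ce^{|x|\cos\alpha}$. Thus $Z(y_0)>0$ at some point $y_0$ of this axis.

Write $U_\lambda(x)=U(\lambda x)$, and define $W_\lambda$ and $Z_\lambda$
likewise. On $\Omega_k=\Omega\cap B_k$, let $\phi^{(k)}\in H^1(\Omega_k)$ be
the solution of
$$
 \Delta\phi^{(k)}=\lambda^2\phi^{(k)},\qquad
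 \phi^{(k)}-Z_\lambda\in H_0^1(\Omega_k).
$$
We use the maximum principle in the following form. If $h\in H^1(\Omega_k)$
solves $\Delta h=\lambda^2h$ and is bounded above by an element of
$H_0^1(\Omega_k)$, then $h\le0$. Indeed, $\max\{h,0\}$ belongs to
$H_0^1(\Omega_k)$ and can be taken as a test function.
We apply this to $\phi^{(k)}-U_\lambda$, $-\phi^{(k)}$ and
$U_\lambda-W_\lambda-\phi^{(k)}$, and find
\begin{equation}\label{trap}
 Z_\lambda\le\phi^{(k)}\le U_\lambda\quad\text{in }\Omega_k.
\end{equation}

Let $\chi\in C_0^\infty(B_k)$. The function $\chi Z_\lambda$ is Lipschitz
and compactly supported in $\Omega_k$, so $\chi\phi^{(k)}\in H_0^1(\Omega_k)$.
Testing the equation with $\chi^2\phi^{(k)}$, we obtain
\begin{equation}\label{cacc}
 \int_{\Omega_k}|\nabla(\chi\phi^{(k)})|^2dx
 \le\int_{\Omega_k}|\nabla\chi|^2|\phi^{(k)}|^2dx
 \le\int_{\R^n}|\nabla\chi|^2U_\lambda^2\,dx.
\end{equation}
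By \eqref{trap} and interior estimates, a subsequence of $\phi^{(k)}$
converges locally uniformly in $\Omega$ to a smooth solution $\phi_\lambda$
with $Z_\lambda\le\phi_\lambda\le U_\lambda$. By \eqref{cacc} and weak
compactness, $\chi\phi_\lambda\in H_0^1(\Omega)$ for every
$\chi\in C_0^\infty(\R^n)$. As $\Omega$ is connected and
$Z_\lambda\not\equiv0$, the strong maximum principle gives $\phi_\lambda>0$.
Now \eqref{ph1} and \eqref{ph2} follow from \eqref{U1} and \eqref{U2}.

Finally, $h(y)=\phi_\lambda(y/\lambda)$ is a positive solution of
$\Delta h=h$ in $\Gamma_{3\alpha}$ with $h(y_0)\ge Z(y_0)$.
The Harnack inequality in $\Gamma_{3\alpha}$ bounds $h$ from below on the
compact set $\{y\in\overline{\Gamma_{2\alpha}}\mid1/4\le|y|\le4\}$ by a
positive constant depending only on $n$ and $\alpha$. This is \eqref{ph3}.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th1}}
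Let $u$ be a solution on $[0,T)$. We shall bound $T$ from above.
For $0<\lambda\le1$, set
$$
 g_\lambda(t,x)=e^{-\lambda t}\phi_\lambda(x),\qquad
 J_\lambda=\int_\Omega(u_1+\lambda u_0)\phi_\lambda\,dx.
$$
By \eqref{data} we have $J_\lambda>0$. Fix a smooth nonincreasing function
$\eta$ on $[0,\infty)$ which equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$.
For $0<\tau<T$, let $\eta_\tau(t)=\eta(t/\tau)^{2p'}$ and
\begin{align*}
 Q_\tau&=\{(t,x)\in[\tau/2,\tau]\times\Omega\mid|x|\le t+R\},\\
 D_\tau&=\{(t,x)\in Q_\tau\mid x\in\Gamma_{2\alpha},\ |x|\ge\tau/4\}.
\end{align*}
In \eqref{sol} we take $\psi=e^{-\lambda t}\eta_\tau$ and
$\phi=\chi\phi_\lambda$, where $\chi=1$ on $B_{\tau+R+1}$.
Since $u(t)\in H_0^1(\Omega)$ vanishes for $|x|>t+R$, we have
$\int\nabla u\cdot\nabla\phi\,dx=-\lambda^2\int u\phi_\lambda\,dx$
for almost all $t<\tau$. Therefore
$$
 \ep J_\lambda+\iint|u|^pg_\lambda\eta_\tau
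 =\iint ug_\lambda(\eta_\tau''-2\lambda\eta_\tau').
$$
As $2p'-2=2p'/p$, it follows that
\begin{equation}\label{basic}
 \ep J_\lambda+\iint|u|^pg_\lambda\eta_\tau
 \le C\,\frac{1+\lambda\tau}{\tau^2}\iint_{Q_\tau}|u|g_\lambda\eta_\tau^{1/p}.
\end{equation}

Let $\tau\ge2R$. On $Q_\tau$ we have $|x|\le2\tau$, and $q:=t+2R-|x|$ lies
in $[1,3\tau]$. With $\delta=(1-\cos\alpha)/2<1/4$, Lemma \ref{lem1} gives
\begin{alignat}{2}
\label{g1}
 g_\lambda&\lesssim(1+\lambda\tau)^{-\frac{n-1}2}e^{-\lambda q}
 &\qquad&\text{on }D_\tau,\\
\label{g2}
 g_\lambda&\lesssim e^{-\delta\lambda\tau}
 &&\text{on }Q_\tau\setminus D_\tau,\\
\label{g3}
 g_\lambda&\ge c
 &&\text{on }D_\tau,\ \text{ if }1\le\lambda\tau\le2.
\end{alignat}

\medskip\noindent{\em Step 1: a lower bound inside the cone.}
We take $\lambda=1$ in \eqref{basic}. By the Young inequality and
\eqref{g2}, the contribution of $Q_\tau\setminus D_\tau$ to the right-hand
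side is at most
$$
 \iint|u|^pg_1\eta_\tau+C\tau^{n+1}e^{-\delta\tau}.
$$
Put
\begin{equation}\label{tau0}
 \tau_0=C_0\log(2+1/\ep).
\end{equation}
We choose $C_0$, independently of $\ep$, so large that $\tau_0\ge2R$ and
$C\tau^{n+1}e^{-\delta\tau}\le\ep J_1/2$ for all $\tau\ge\tau_0$.
For such $\tau$, the H\"older inequality and \eqref{g1} yield
$$
 \ep\lesssim\frac1\tau\iint_{D_\tau}|u|g_1
 \lesssim\tau^{-1-\frac{n-1}2+\frac n{p'}}
 \Big(\iint_{D_\tau}|u|^p\Big)^{1/p}.
$$
Equivalently,
\begin{equation}\label{low}
 \iint_{D_\tau}|u|^p\ge c\,\ep^p\tau^{\,n-\frac{(n-1)p}2}
 \qquad(\tau_0\le\tau<T).
\end{equation}

\medskip\noindent{\em Step 2: the case $p<p_S(n)$.}
Let $\tau_0\le\tau<T/2$. We use \eqref{basic} with $\lambda=1/\tau$ and with
$2\tau$ in place of $\tau$. By \eqref{ph1}, $g_{1/\tau}\lesssim1$ on
$Q_{2\tau}$. Hence \eqref{g3} and the Young inequality give
$$
 \iint_{D_\tau}|u|^p\lesssim\iint|u|^pg_{1/\tau}\eta_{2\tau}
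 \lesssim\tau^{-2p'}\iint_{Q_{2\tau}}g_{1/\tau}\lesssim\tau^{n+1-2p'}.
$$
A direct computation shows that
\begin{equation}\label{expo}
 n-\frac{(n-1)p}2-(n+1-2p')=\frac{\gamma(n,p)}{2(p-1)}.
\end{equation}
Since $\gamma(n,p)>0$, comparison with \eqref{low} gives
$\tau\lesssim\ep^{-2p(p-1)/\gamma(n,p)}$. Consequently
\begin{equation}\label{Tsub}
 T\le2\tau_0+C\ep^{-2p(p-1)/\gamma(n,p)}.
\end{equation}

\medskip\noindent{\em Step 3: the case $p=p_S(n)$.}
From $\gamma(n,p)=0$ and \eqref{expo} we have
\begin{equation}\label{beta}
 \beta:=\frac{n-1}2-\frac1p=n-\frac{(n-1)p}2=n+1-2p'>0.
\end{equation}
Following an idea of Wakasa and Yordanov \cite{WY}, we superpose the
functions $g_\lambda$. Let
$$
 \Phi=\sum_\lambda\lambda^\beta g_\lambda,\qquad
 \Psi_\tau=\tau^{-2}\sum_\lambda\lambda^\beta(1+\lambda\tau)g_\lambda,
$$
where $\lambda$ runs through $1,1/2,1/4,\dots$. Set
$$
 I(\tau)=\iint|u|^p\Phi\eta_\tau,\qquad
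 I^*(\tau)=\iint_{Q_\tau}|u|^p\Phi\eta_\tau.
$$
We multiply \eqref{basic} by $\lambda^\beta$, sum, and apply the H\"older
inequality. The result is
\begin{equation}\label{I1}
 I(\tau)\lesssim I^*(\tau)^{1/p}
 \Big(\iint_{Q_\tau}\Psi_\tau^{p'}\Phi^{1-p'}\Big)^{1/p'}.
\end{equation}
We claim that
\begin{equation}\label{log}
 \iint_{Q_\tau}\Psi_\tau^{p'}\Phi^{1-p'}\lesssim\log\tau
 \qquad(\tau\ge\tau_0).
\end{equation}

On $D_\tau$ we have $\Phi\ge c\tau^{-\beta}$ by \eqref{g3}.
Splitting the sum at $\lambda=1/\tau$ and using \eqref{g1}, we also get
$$
 \Psi_\tau\lesssim\tau^{-2-\beta}
 +\tau^{-\frac{n+1}2}\sum_\lambda\lambda^{1/p'}e^{-\lambda q}
 \lesssim\tau^{-\frac{n+1}2}q^{-1/p'},
$$
because $2+\beta=(n+1)/2+1/p'$ and $q\le3\tau$. Thus
$$
 \iint_{D_\tau}\Psi_\tau^{p'}\Phi^{1-p'}
 \lesssim\tau^{\,n-\frac{n+1}2p'+\beta(p'-1)}\int_1^{3\tau}\frac{dq}q
 \lesssim\log\tau,
$$
since the power of $\tau$ equals $n+1-2p'-\beta=0$.

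On $Q_\tau\setminus D_\tau$ we have no lower bound for $\Phi$.
However, the H\"older inequality for sums and \eqref{g2} show that
$$
 \Psi_\tau^{p'}\Phi^{1-p'}
 \le\tau^{-2p'}\sum_\lambda\lambda^\beta(1+\lambda\tau)^{p'}g_\lambda
 \lesssim\tau^{-2p'-\beta}=\tau^{-n-1}
$$
there. The measure of $Q_\tau$ is $O(\tau^{n+1})$, so \eqref{log} follows.

We now turn \eqref{I1} into a differential inequality by the device of
\cite{IS,ISW}. By the Fubini theorem,
$$
 Y(\tau):=\int_0^\tau I^*(\rho)\frac{d\rho}\rho
 =\iint|u|^p\Phi\,\Theta(t/\tau),\qquad
 \Theta(s):=\int_{\max\{s,1/2\}}^\infty\eta(\sigma)^{2p'}\frac{d\sigma}\sigma.
$$
Since $\eta$ is nonincreasing, $\Theta\le\eta^{2p'}\log2$, and so $Y\le I$.
From \eqref{I1} and \eqref{log} we obtain
\begin{equation}\label{ode}
 Y(\tau)^p\lesssim(\log\tau)^{p-1}\,\tau Y'(\tau)\qquad(\tau_0\le\tau<T).
\end{equation}
On the other hand, $\Theta$ is a positive constant on $[0,1/2]$.
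The sets $D_{2^j\tau_0}$ with $j\ge0$ and $2^j\tau_0\le\tau/2$ overlap only
in null sets. By \eqref{g3}, \eqref{low} and \eqref{beta}, each of them
contributes at least $c\ep^p$ to $Y(\tau)$. Hence
\begin{equation}\label{Ylow}
 Y(\tau)\ge c\,\ep^p\log\tau\qquad(4\tau_0^2\le\tau<T).
\end{equation}
Suppose that $4\tau_0^2\le\tau<\sqrt T$. Integrating $Y'/Y^p$ over
$[\tau,\tau^2]$ and using \eqref{ode}, we find
$Y(\tau)^{1-p}\ge c(\log\tau)^{2-p}$. Together with \eqref{Ylow}, this gives
$\log\tau\lesssim\ep^{-p(p-1)}$. We conclude that
\begin{equation}\label{Tcrit}
 T\le16\tau_0^4+\exp\big(C\ep^{-p(p-1)}\big).
\end{equation}
The theorem follows from \eqref{Tsub} and \eqref{Tcrit}.
\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Lemma \ref{lem2}}
Let $\{e_j\}$ be an orthonormal basis of $L^2(\Sigma)$ with
$\Lambda e_j=\nu_je_j$. If $u\in C_0^\infty(\Omega)$ and
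$r^{(n-1)/2}u=\sum_jv_j(r)e_j(\omega)$, then
$$
 \int_\Omega|\nabla u|^2dx
 =\sum_j\int_0^\infty\Big(|v_j'|^2+\frac{\nu_j^2-1/4}{r^2}|v_j|^2\Big)dr.
$$
Finite sums with $v_j\in C_0^\infty(0,\infty)$ give elements of
$H_0^1(\Omega)$, because $e_j\in H_0^1(\Sigma)$. They are dense, as one sees
by truncating the expansion above. Hence the Dirichlet realization of
$-\Delta$ is unitarily equivalent to $\bigoplus_jA_{\nu_j}$, where $A_\nu$ is
the Friedrichs extension of $-\partial_r^2+(\nu^2-1/4)r^{-2}$ in
$L^2(0,\infty)$.

We recall the kernel $K_\nu(t,r,\rho)$ of $A_\nu^{-1/2}\sin(tA_\nu^{1/2})$
with respect to $d\rho$; see Cheeger and Taylor \cite{CT} or
\cite[Chapter 8, Section 8]{T}. For $t>0$ put
$$
 y=\frac{t^2-(r-\rho)^2}{2r\rho}.
$$
Then $K_\nu=0$ for $y<0$. If $y=1-\cos\vartheta$ with $0<\vartheta<\pi$, then
\begin{equation}\label{KP}
 K_\nu=\frac12P_{\nu-1/2}(\cos\vartheta)
 =\frac1\pi\int_0^\vartheta
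 \frac{\cos\nu\xi}{\sqrt{2(\cos\xi-\cos\vartheta)}}\,d\xi.
\end{equation}
If $y=1+\cosh\vartheta$ with $\vartheta>0$, then
\begin{equation}\label{KQ}
 K_\nu=\frac{\cos\pi\nu}\pi Q_{\nu-1/2}(\cosh\vartheta)
 =\frac{\cos\pi\nu}\pi\int_\vartheta^\infty
 \frac{e^{-\nu\xi}}{\sqrt{2(\cosh\xi-\cosh\vartheta)}}\,d\xi.
\end{equation}
Here $P_{\nu-1/2}$ and $Q_{\nu-1/2}$ are the Legendre functions.

\begin{proposition}\label{prop41}
Let $0<\theta\le1/2$. There is a nonnegative function $k\in L^1(0,\infty)$
such that $k(y)\lesssim y^{-\theta/2}$ for $0<y<1$, and
$$
 \nu_j^\theta\,|K_{\nu_j}(t,r,\rho)|\le k(y)
 \qquad\text{for all $j$ and all $y>0$, $y\ne2$}.
$$
\end{proposition}

\begin{proof}
Consider \eqref{KP} first. The function
$A(\xi)=(2(\cos\xi-\cos\vartheta))^{-1/2}$ is increasing on $(0,\vartheta)$.
By the concavity of the sine,
$$
 2(\cos\xi-\cos\vartheta)\ge(\vartheta-\xi)\sin\vartheta.
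$$
Let $\ell=\min\{\vartheta,1/\nu\}$. The integral over
$(\vartheta-\ell,\vartheta)$ is at most $2(\ell/\sin\vartheta)^{1/2}$ in
absolute value. If $\ell<\vartheta$, the second mean value theorem bounds the
rest of the integral by
$2A(\vartheta-\ell)/\nu\le2(\ell/\sin\vartheta)^{1/2}$.
Since $\ell^{1/2}\le\vartheta^{1/2-\theta}\nu^{-\theta}$, we get
$$
 \nu^\theta|K_\nu|\lesssim\vartheta^{1/2-\theta}(\sin\vartheta)^{-1/2}
 \lesssim y^{-\theta/2}(2-y)^{-1/4}\qquad(0<y<2).
$$

In \eqref{KQ} we use $\cosh\xi-\cosh\vartheta\ge(\xi-\vartheta)\sinh\vartheta$,
which gives
$$
 |K_\nu|\lesssim|\cos\pi\nu|\,e^{-\nu\vartheta}(\nu\sinh\vartheta)^{-1/2}.
$$
The right-hand side vanishes for $\nu=1/2$. As the spectrum is discrete, all
other eigenvalues are at least $1/2+\delta_1$ for some $\delta_1>0$. Hence
$$
 \nu_j^\theta|K_{\nu_j}|\lesssim y^{-3/4-\delta_1}(y-2)^{-1/4}\qquad(y>2).
$$
These two bounds define a function $k$ with the required properties.
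\end{proof}

\begin{proof}[Proof of Lemma \ref{lem2}]
By the Duhamel formula, Proposition \ref{prop41} and the Minkowski inequality,
\begin{equation}\label{duh}
 \|\mathcal LG(t,r)\|_{s+\theta}
 \le\int_0^t\!\!\int_{|r-\rho|<t-\tau}k(y)\,\|G(\tau,\rho)\|_s\,d\rho\,d\tau,
\end{equation}
where $\rho>0$ and $y$ is formed with $t-\tau$ in place of $t$. We introduce
$$
 q=\bar t-r,\qquad\sigma=\tau+2R-\rho,\qquad m=q-\sigma.
$$
On the support of $G$ we have $\sigma\ge R\ge1$. Since $t-\tau=m+r-\rho$,
we have $m>0$ in the region of integration. In particular, the integral
vanishes if $q<R$, that is, if $r>t+R$. For $r\le t+R$, it is at most
\begin{equation}\label{M}
 \int_1^q\sigma^{-b}\int_0^{r+m/2}k(y)(\rho+\sigma)^{-1-a}\,d\rho\,d\sigma,
 \qquad y=\frac{m(m+2r-2\rho)}{2r\rho}.
\end{equation}

For fixed $\sigma$, we take $y\in(0,\infty)$ as the variable of integration.
Then
$$
 \rho=\frac{m(m+2r)}{2(m+ry)},\qquad
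 \Big|\frac{d\rho}{dy}\Big|=\frac{r\rho}{m+ry}.
$$
Using $m+ry\ge(m+r)\min\{1,y\}$ and $\theta/2<a<1$, we obtain
\begin{align}\label{J1}
 \int_0^{r+m/2}k(y)\rho^{-1-a}d\rho
 &\lesssim\frac r{m^a(m+r)^a}\int_0^\infty k(y)(m+ry)^{a-1}dy
 \lesssim\frac{r\,m^{-a}}{m+r}.
\end{align}
Similarly,
\begin{align}\label{J0}
 \int_0^{r+m/2}k(y)\,d\rho
 &\lesssim rm(m+r)\int_0^\infty\frac{k(y)\,dy}{(m+ry)^2}
 \lesssim r\Big(1+\frac rm\Big)^{\theta/2}.
\end{align}
Indeed, the last integral is $O(m^{-2})$ when $r\le m$. When $r>m$, its part
over $(0,1)$ is $O(m^{-2}(m/r)^{1-\theta/2})$, and its part over $(1,\infty)$
is $O(r^{-2})$.

We now estimate \eqref{M}. Where $\sigma\le q/2$, we have $m\ge q/2$ and
$m+r\ge\bar t/2$. By \eqref{J1}, this part is at most $CE_b(t)w_a(t,r)$.
For the part $\sigma\ge q/2$ there are two cases.
If $r\ge q$, then $r\ge\bar t/2$, and \eqref{J1} gives the bound
$$
 Cq^{-b}\int_0^qm^{-a}dm\lesssim q^{1-b}\,w_a(t,r).
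$$
If $r\le q$, then $q\ge\bar t/2$, and \eqref{J0} gives the bound
$$
 Cq^{-1-a-b}\,r\int_0^q\Big(\frac qm\Big)^{\theta/2}dm
 \lesssim q^{1-b}\,w_a(t,r).
$$
It remains to note that
$q^{1-b}\lesssim\int_{q/2}^q\sigma^{-b}d\sigma\le E_b(t)$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proof of Theorem \ref{th2}}
We begin with the nonlinear term. The Dirichlet heat kernel of $\Sigma$ is
nonnegative and is dominated by the heat kernel of $S^{n-1}$. For $s>0$, the
operator $(1-\Delta_\Sigma)^{-s/2}$ is a constant multiple of
$\int_0^\infty t^{s/2-1}e^{-t}e^{t\Delta_\Sigma}dt$, so it is dominated by the
corresponding operator on the sphere. Therefore
\begin{equation}\label{sob}
 \|f\|_{L^m(\Sigma)}\lesssim\|f\|_s
 \qquad\text{whenever }H^s(S^{n-1})\subset L^m(S^{n-1}).
\end{equation}
In particular, the eigenfunctions $e_j$ are bounded.

\begin{proposition}\label{prop51}
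Let $2\le n\le5$ and $(n-3)(p-1)\le2$. Let $0<\theta\le1/2$ if $n\le3$, and
$\theta=1/2$ if $n\ge4$. Then, for $f,h\in\mathcal H^{1+\theta}$, we have
$|f|^p\in\mathcal H^1$ and
\begin{align}
\label{N1}
 \big\||f|^p\big\|_1&\lesssim\|f\|_{1+\theta}^p,\\
\label{N2}
 \big\||f|^p-|h|^p\big\|_0
 &\lesssim(\|f\|_{1+\theta}+\|h\|_{1+\theta})^{p-1}\|f-h\|_\theta.
\end{align}
\end{proposition}

\begin{proof}
If $n\le3$, then $\mathcal H^{1+\theta}\subset L^\infty$ by \eqref{sob}.
This gives \eqref{N2}, and \eqref{N1} follows from the chain rule in
$\mathcal H^1=H_0^1(\Sigma)$.

Let $n=4$ or $5$. By \eqref{sob}, $\mathcal H^{1/2}\subset L^{8/3}$.
Moreover $\mathcal H^{3/2}\subset L^m$ for all finite $m$ if $n=4$, and for
$m\le8$ if $n=5$. In the latter case $p\le2$, so the values $m=8(p-1)$ and
$m=8(4p-3)/5$ are admissible in both dimensions.
Now \eqref{N2} follows from the H\"older inequality with $1/2=1/8+3/8$.

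By \eqref{N2} and lower semicontinuity, it suffices to prove \eqref{N1} for
a finite linear combination $f$ of the $e_j$. Write $f^{[l]}=|f|^{l-1}f$.
For $l\ge1$ we have the Stroock--Varopoulos inequalities
\begin{equation}\label{SV}
 \|f^{[l]}\|_s^2\le\frac{l^2}{2l-1}\,
 \big(\Lambda^{2s}f,f^{[2l-1]}\big)_{L^2}\qquad(s=1/2,\ 1).
\end{equation}
We recall the proof, to show that no regularity of $\Sigma$ is involved.
For $s=1$, \eqref{SV} is the chain rule. For $s=1/2$, subordination shows that
$e^{-t\Lambda}$ has a symmetric kernel $P_t\ge0$ and that $e^{-t\Lambda}1\le1$.
For $h_1,h_2\in L^2(\Sigma)$,
\begin{align*}
 (h_1-e^{-t\Lambda}h_1,h_2)_{L^2}
 &=\frac12\int_\Sigma\int_\Sigma
 (h_1(\omega)-h_1(\omega'))(h_2(\omega)-h_2(\omega'))
 P_t\,d\omega d\omega'\\
 &\quad+\int_\Sigma h_1h_2\,(1-e^{-t\Lambda}1)\,d\omega.
\end{align*}
The Cauchy--Schwarz inequality gives, for real $\xi$ and $\zeta$,
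$$
 (\xi^{[l]}-\zeta^{[l]})^2
 \le\frac{l^2}{2l-1}(\xi-\zeta)(\xi^{[2l-1]}-\zeta^{[2l-1]}).
$$
So the value of the above form at $(f^{[l]},f^{[l]})$ is at most
$l^2/(2l-1)$ times its value at $(f,f^{[2l-1]})$. Dividing by $t$ and letting
$t\to0$, we obtain \eqref{SV}.

We apply \eqref{SV} twice. With $s=1/2$ and $l=2p-1$, it gives
$$
 \|f^{[2p-1]}\|_{1/2}^2
 \lesssim\|\Lambda f\|_{L^{8/3}}\|f\|_{L^{8(4p-3)/5}}^{4p-3}
 \lesssim\|f\|_{3/2}^{4p-2}.
$$
With $s=1$ and $l=p$, it then gives
$$
 \big\||f|^p\big\|_1^2=\|f^{[p]}\|_1^2
 \lesssim\|f\|_{3/2}\|f^{[2p-1]}\|_{1/2}\lesssim\|f\|_{3/2}^{2p},
$$
which is \eqref{N1}.
\end{proof}

The next proposition is stated so that it can also be used in Section 6.

\begin{proposition}\label{prop52}
Let $\Omega$ be a cone \eqref{exact}, $2\le n\le5$, $(n-3)(p-1)\le2$ and
$u_0,u_1\in C_0^\infty(\Omega)$. Let $0<a<1$ and $a\le\kappa-1$, and suppose
that $a>1/4$ if $n\ge4$. There is $c_0>0$ such that, if $T\in(0,\infty]$ and
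\begin{equation}\label{small}
 \ep^{p(p-1)}E_{ap}(T)\le c_0,
\end{equation}
then \eqref{eq} has a solution in
$C([0,T);H_0^1(\Omega))\cap C^1([0,T);L^2(\Omega))$.
\end{proposition}

\begin{proof}
Take $\theta=\min\{a,1/2\}$ if $n\le3$, and $\theta=1/2$ if $n\ge4$.
Then $\theta/2<a$. Fix $a_0$ with $\max\{a,1/p\}<a_0<1$.

Let $u^0$ be the solution of the homogeneous linear Dirichlet problem with
data $(u_0,u_1)$, and let $v^0=r^{(n-1)/2}u^0$. The function
$z=\eta(t)(u_0+tu_1)$, with $\eta$ as in Section 3, is smooth and compactly
supported in $[0,\infty)\times\Omega$, and
$$
 v^0=r^{\frac{n-1}2}z-\mathcal L\big[r^{\frac{n-1}2}(z_{tt}-\Delta z)\big].
$$
By Lemma \ref{lem2}, with $a_0$ in place of $a$ and $b=2$, the function $v^0$
vanishes for $r>t+R$ and satisfies
\begin{equation}\label{free}
 \|v^0(t,r)\|_{1+\theta}\lesssim w_{a_0}(t,r).
\end{equation}

We look for a solution of \eqref{eqv} of the form $v=\ep v^0+V$.
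Let $X$ be the set of measurable functions
$V:(0,T)\times(0,\infty)\to\mathcal H^{1+\theta}$ which vanish for $r>t+R$
and satisfy
$$
 \|V(t,r)\|_{1+\theta}\le M\ep^pw_a(t,r)\quad\text{a.e.},
$$
where $M$ is chosen below. By the Fatou lemma, $X$ is complete for the
distance
$$
 d(V,\tilde V)=\operatorname*{ess\,sup}_{0<t<T,\ 0<r<t+R}
 \frac{\|V(t,r)-\tilde V(t,r)\|_\theta}{w_a(t,r)}.
$$
Put $N(V)=r^{-\kappa}|\ep v^0+V|^p$. The condition $(n-3)(p-1)\le2$ is
equivalent to $\kappa\le p$. Hence, for $r\le t+R$,
$$
 r^{-\kappa}(r/\bar t\,)^p\le\bar t^{\,-\kappa}\le\bar t^{\,-1-a}.
$$
Write $q=\bar t-r$ and $b=a_0(p-1)+a$. For $V,\tilde V\in X$,
Proposition \ref{prop51} and \eqref{free} give
\begin{align*}
 \|N(V)\|_1&\lesssim\bar t^{\,-1-a}
 \big(\ep^pq^{-a_0p}+M^p\ep^{p^2}q^{-ap}\big),\\
 \|N(V)-N(\tilde V)\|_0&\lesssim\bar t^{\,-1-a}
 \big(\ep^{p-1}q^{-b}+M^{p-1}\ep^{p(p-1)}q^{-ap}\big)\,d(V,\tilde V),
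\end{align*}
with constants independent of $M$. Since $a_0p>1$, we have
$E_{a_0p}(T)\lesssim1$, and the H\"older inequality gives
$$
 E_b(T)\le E_{a_0p}(T)^{1/p'}E_{ap}(T)^{1/p}\lesssim E_{ap}(T)^{1/p}.
$$
We apply Lemma \ref{lem2} with $s=1$ and with $s=0$, splitting the source in
proportion to the two terms of its bound. Using \eqref{small}, we get
\begin{align*}
 \|\mathcal LN(V)(t,r)\|_{1+\theta}&\le C_1(1+M^pc_0)\,\ep^pw_a(t,r),\\
 d(\mathcal LN(V),\mathcal LN(\tilde V))
 &\le C_1(c_0^{1/p}+M^{p-1}c_0)\,d(V,\tilde V),
\end{align*}
where $C_1$ does not depend on $M$ or $c_0$. Choose $M=2C_1$ and then $c_0$
small. Then $\mathcal LN$ is a contraction of $X$ into itself.
Let $V$ be its fixed point, and let $u=r^{-(n-1)/2}(\ep v^0+V)$.

The function $\|N(V)(t,r)\|_0$ is bounded and vanishes for $r>t+R$. Thus
$|u|^p=r^{-(n-1)/2}N(V)$ belongs to $L^\infty_{\rm loc}([0,T);L^2(\Omega))$.
By construction, $u$ is the finite energy solution of the linear Dirichlet
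problem with this source and with data $\ep(u_0,u_1)$. So it has the stated
regularity and satisfies \eqref{sol}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th2}]
We have
\begin{equation}\label{kap}
 (\kappa-1)p=1-\gamma(n,p)/2.
\end{equation}
Hence $\kappa-1>1/p$ when $p>p_S(n)$, and we can choose
$1/p<a<\min\{1,\kappa-1\}$. If $n\ge4$, then $p\le3$, and so $a>1/4$.
Since $ap>1$, the number $E_{ap}(\infty)$ is finite. Therefore \eqref{small}
holds with $T=\infty$ for all small $\ep$, and Proposition \ref{prop52}
applies.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Estimates of the lifespan}
The arguments above also bound $T_\ep$ from both sides. The orders are those
familiar from the whole space; see \cite{LS,TW} and the references in
\cite{ISW}. We set
$$
 p_*(2)=3,\qquad p_*(3)=2,\qquad p_*(4)=\frac{11}6,\qquad p_*(5)=\frac{13}8.
$$
In each case $p_*(n)<p_S(n)$.

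\begin{proposition}\label{prop61}
Let $\ep$ be sufficiently small.

{\rm(i)} Under the assumptions of Theorem \ref{th1},
$$
 T_\ep\le\left\{\begin{array}{ll}
 C\ep^{-2p(p-1)/\gamma(n,p)}&(1<p<p_S(n)),\\[2pt]
 \exp\big(C\ep^{-p(p-1)}\big)&(p=p_S(n)).
 \end{array}\right.
$$

{\rm(ii)} If $2\le n\le5$, $\Omega$ is a cone \eqref{exact} and
$u_0,u_1\in C_0^\infty(\Omega)$, then
$$
 T_\ep\ge\left\{\begin{array}{ll}
 c\,\ep^{-2p(p-1)/\gamma(n,p)}&(p_*(n)<p<p_S(n)),\\[2pt]
 \exp\big(c\,\ep^{-p(p-1)}\big)&(p=p_S(n)).
 \end{array}\right.
$$
\end{proposition}

\begin{proof}
By \eqref{tau0}, $\tau_0=O(\log(1/\ep))$ as $\ep\to0$. So the terms containing
$\tau_0$ in \eqref{Tsub} and \eqref{Tcrit} can be absorbed, which proves (i).

For (ii) we take $a=\kappa-1$ in Proposition \ref{prop52}.
The inequality $p>p_*(n)$ says exactly that $a>0$ if $n\le3$, and that
$a>1/4$ if $n\ge4$. The inequality $p\le p_S(n)$ implies
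$(n-3)(p-1)\le2$ and, by \eqref{kap}, also $a\le1/p<1$.
Using \eqref{kap} again, we have for $T\ge2$
$$
 E_{ap}(T)\lesssim\left\{\begin{array}{ll}
 T^{\gamma(n,p)/2}&(p<p_S(n)),\\[2pt]
 \log T&(p=p_S(n)).
 \end{array}\right.
$$
Thus \eqref{small} holds when $T$ equals the asserted lower bound with $c$
small enough.
\end{proof}

\end{document}
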